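\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\title{Locally Stationary Distributions at the Recovery Threshold}
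\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liu, Mohanty, Raghavendra, Rajaraman and Wu proved that Glauber dynamics weakly recovers a sufficiently strong planted spike in about $n^5$ updates, although it mixes slowly. We improve the signal strength, the correlation and the running time.
\begin{enumerate}
\item In the spiked Wigner model, Glauber dynamics from any starting point weakly recovers the spike for \emph{every} signal strength $\lambda>1$, which is the information-theoretic threshold. Any $\omega(n^2)$ number of updates suffices, and no mixing assumption is needed.
\item For every $\lambda>1$, simulated annealing with a similar number of updates attains the correlation of a sample from the true posterior.
\item For strong spikes with spectrally bounded noise, $\omega(n\log n)$ updates suffice, as those authors predicted. For the sparse stochastic block model, $n^{1+o_d(1)}$ updates suffice.
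\end{enumerate}
\end{abstract}

\section{Introduction}

Glauber dynamics is the simplest algorithm to try on an inference problem over the hypercube, but mixing times say little about it. Once the signal is recoverable, the symmetry $x\mapsto-x$ creates a bottleneck that takes exponential time to cross.

Liu, Mohanty, Raghavendra, Rajaraman and Wu \cite{LMRRW24} got around this by studying \emph{locally stationary distributions}, from which the chain produces little entropy. Every reversible chain reaches one quickly, and for spiked matrices they showed that such distributions correlate with the spike. Their theorem needs a large signal and $\widetilde\Theta(n^5)$ updates. Power iteration, by comparison, works at the optimal signal strength with logarithmically many passes.

\begin{question}
Does Glauber dynamics recover a planted spike whenever recovery is possible? How many updates does it need?
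\end{question}

\subsection{Recovery from local stationarity}

Write $\mu_{A,y}(x)\propto\exp(\frac12\ip{x,Ax}+\ip{y,x})$ for an Ising model on $\{\pm1\}^n$, and $\mu_A=\mu_{A,0}$. Our Glauber dynamics $(x_t)$ resamples each spin at rate one, so \emph{time $T$ corresponds to $nT$ updates}. The spike is $\sigma\in\{\pm1\}^n$, and we set $v=\sigma/\sqrt n$ and $R(x)=\ip{x,\sigma}/n$.

\paragraph{The spiked Wigner model.}
Let $\sigma$ be uniform, and let $W$ be an independent GOE matrix with off-diagonal variance $1/n$. We observe $M=W+\lambda vv^\top$. Weak recovery is possible exactly when $\lambda>1$ \cite{DAM17}. Put $\pi_\beta=\mu_{\beta M}$, so that $\pi_\lambda$ is the posterior. With $Z$ a standard Gaussian, let $r_*(\beta,\lambda)$ be the largest $r$ occurring in a solution of
\begin{equation}\label{eq:rs}
r=\E\tanh(\beta\lambda r+\beta\sqrt q Z),\qquad q=\E\tanh^2(\beta\lambda r+\beta\sqrt q Z).
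\end{equation}

\begin{theorem}\label{thm:main}
Fix $0<\beta\le1$ and $\lambda>0$, and let $T=\omega(n)$. With probability $1-o(1)$ over $(\sigma,W)$, the following holds for every $x_0$. Run Glauber dynamics for $\pi_\beta$ from $x_0$ until a uniform time $t\in[0,T]$. Then, with probability $1-o(1)$,
\[
|R(x_t)|=r_*(\beta,\lambda)+o(1).
\]
Moreover, $r_*(\beta,\lambda)>0$ if and only if $\beta\lambda>1$. In particular, Glauber dynamics for $\mu_M$ weakly recovers $\sigma$ for every $\lambda>1$.
\end{theorem}

\begin{remark}
The closest earlier result is due to Rajaraman and Wu \cite{RW25}, who identified the limit \eqref{eq:rs}. They prove convergence to it after $\widetilde O(n^3)$ updates for $\beta<1$, $\beta\lambda\neq1$, \emph{assuming} a modified log-Sobolev inequality for the Sherrington--Kirkpatrick (SK) model in every uniform field. By \cite{AKV24} this gives recovery for $\lambda>1/0.295$. The newer mixing results that allow such fields stop near $\beta=1/2$ \cite{Wan26,BLO26}, which corresponds to $\lambda$ near $2$. Theorem~\ref{thm:main} removes the assumption and saves a factor of $n$. It also covers the critical value $\beta=1$, so one chain works for all $\lambda>1$. Unlike \cite{RW25}, we give no rate for the $o(1)$ error.
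\end{remark}

\paragraph{Annealing to the posterior.}
The posterior has $\beta=\lambda>1$, where the noise on its own is in the spin glass phase. Slow cooling nevertheless reaches it, in the following sense.

\begin{theorem}\label{thm:anneal}
Fix $\lambda>1$, and let $T=\omega(n)$ be at most polynomial in $n$. Start from the uniform distribution, and at time $t\in[0,T]$ use the Glauber updates of $\pi_{\lambda t/T}$. With probability $1-o(1)$ over $(\sigma,W)$, the law $\nu_T$ of $x_T$ satisfies
\[
\KL{\nu_T}{\pi_\lambda}=o(n),
\]
and $|R(x_T)|=r_*(\lambda,\lambda)+o(1)$ with probability $1-o(1)$.
\end{theorem}

Here $r_*(\lambda,\lambda)>0$ is the correlation of an exact posterior sample. That annealed Glauber dynamics should attain it was suggested in \cite{RW25}. The paper \cite{LMRRW24} asks a similar question for the block model.

\paragraph{Nearly linear time.}
The authors of \cite{LMRRW24} predicted that $n^{1+o(1)}$ updates suffice in their setting. We prove this. Below, $I_\mu(\nu)$ is the rate at which Glauber dynamics for $\mu$ decreases $\KL\nu\mu$, and $\|A\|_{\infty\to1}=\max_{x\in\{\pm1\}^n}\|Ax\|_1$.

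\begin{theorem}\label{thm:fast}
For all $a\in(0,1)$ and $B>0$ there is $\theta_0$ such that the following holds for each fixed $\theta\ge\theta_0$. Let $\sigma$ be arbitrary, and let $A$ be symmetric with zero diagonal and $\|A\|_{\infty\to1}\le Bn$. Suppose that for some $1\le\Lambda\le n^{1/3}$,
\begin{equation}\label{eq:mlsi}
\KL{\nu}{\mu_{A,zv}}\le\Lambda\, I_{\mu_{A,zv}}(\nu)\qquad\text{for all $\nu$ and all $z\in\R$.}
\end{equation}
Let $T=\omega(\Lambda^5\log n)$. Then from any $x_0$, Glauber dynamics for $\mu_{A+\theta vv^\top}$ at a uniform time $t\in[0,T]$ satisfies $|R(x_t)|\ge a$ with probability $1-o(1)$.
\end{theorem}

\begin{corollary}
Fix $a<1$, and let $\lambda$ be a sufficiently large constant. Glauber dynamics attains correlation $a$, in the above sense, in each of the following cases.
\begin{enumerate}
\item For $\mu_{W+\lambda vv^\top}$, with any $W$ such that $\kappa\preceq W\preceq1-\kappa$ for a fixed $\kappa>0$, after $\omega(n\log n)$ updates.
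\item For $\mu_{\beta(A_G-\frac dn\one\one^\top)/\sqrt d}$, after $n^{1+o_d(1)}$ updates, with high probability over $G$. Here $G$ is the two-community block model with edge probabilities $(d\pm\lambda\sqrt d)/n$, where $d\ge\lambda^2$, and $\beta>0$ is a small absolute constant.
\end{enumerate}
\end{corollary}
\begin{proof}
Diagonal entries do not affect an Ising model. In the first case $B=1$, and $\Lambda=O(1/\kappa)$ by \cite{AJKPV22}. In the second, take $A=\beta(A_G-\E[A_G\mid\sigma])/\sqrt d$ and $\theta=\beta\lambda$. Bernstein's inequality and a union bound give $B=O(1)$, and \cite[Theorem 5.1]{LMRW24} gives \eqref{eq:mlsi} with $\Lambda=n^{o_d(1)}$.
\end{proof}

\subsection{Technical overview}

Local stationarity is useful at two scales.

At the coarse scale, $I(\nu)=o(n)$. We show in Section~\ref{sec:sk} that a sample from $\nu$ then determines an approximate solution of the Thouless--Anderson--Palmer (TAP) equations. A first moment argument identifies its empirical law, for all $\beta\le1$ and also for $\beta>1$ below an explicit energy level. It follows that the correlation solves \eqref{eq:rs}. This leaves the uninformative solution $r=0$.

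At the fine scale, $I(\nu)=o(1)$. Such a distribution cannot sit at a strict saddle of the free energy, because it obeys a \emph{second-order} optimality condition (Lemma~\ref{lem:bochner}). In Section~\ref{sec:recovery} we build a direction of negative curvature at $r=0$ by running the spike-free dynamics for a constant time. This uses only coarse information about the SK model, so no mixing theorem is needed.

For annealing, the chain would have to dissipate $\Omega(n)$ free energy to climb to the energy level where our classification stops. Guerra's bound shows that it has only $o(n)$ to spare.

For Theorem~\ref{thm:fast}, we replace the KL divergence by a potential whose range is $O(\log n)$. This proof is independent of the others, and we give it first as a warmup.

\subsection{Related work}

Section~\ref{sec:sk} is closest to two preprints of OpenAI, which prove a spectral gap \cite{OAI26a} and cutoff \cite{OAI26b} for the \emph{zero-field} SK model at $\beta<1$. Four of our ingredients appear there:
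\begin{itemize}
\item a version of Bolthausen's iteration \cite{Bol14} started at a spin sample;
\item uniform estimates for words in a GOE matrix and diagonal matrices;
\item a volume bound for approximate TAP solutions, combined with a scalar entropy inequality;
\item control of entropy through Gaussian observations.
\end{itemize}
We claim no priority for these. We need them with a uniform external field and at $\beta\ge1$, so we prove the required versions in full. Counting TAP solutions goes back to Bray and Moore \cite{BM80}; see also \cite{FMM21}.

Paliy and Sohn \cite{PS26} show that for large $\lambda$, Glauber dynamics from a correlated start samples a phase of the posterior in total variation with $O(n\log n)$ updates. Gheissari, Grant and Yu \cite{GGY26} treat Langevin dynamics for spiked matrices at large signal strength, and Das and Schramm \cite{DS26} treat tensor PCA. Sampling from the high-temperature SK model, including by annealing, is studied in \cite{DHMR26,HLY26}. Li \cite{Li26} studies sampling for the spiked model in the replica symmetric regime. We have not compared that preprint with Theorem~\ref{thm:anneal} in detail, and we do not claim novelty for posterior sampling as such. Our theorem concerns one plain chain with a nearly quadratic number of updates, and it gives no total variation guarantee.

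\subsection{Open problems}

\begin{problem}[Both improvements at once]
Does Theorem~\ref{thm:main} hold for $T=\omega(\log n)$?
\end{problem}
\begin{problem}[Sparse graphs]
Does Glauber dynamics recover communities down to the Kesten--Stigum threshold?
\end{problem}

\section{Preliminaries}

Constants $c,C>0$ are independent of $n$ and may change from line to line. Scalar functions and products of vectors act coordinatewise, and a vector used as a matrix means the corresponding diagonal matrix. We write $\tau=\frac1n\mathrm{tr}$, so $\tau$ of a vector is its average entry. Distributions on the cube have full support. Let $D_j\phi(x)=\frac12(\phi(x^{j\to+})-\phi(x^{j\to-}))$. For vector-valued $\phi$, let $(D\phi)_{ij}=D_j\phi_i$. A bounded scalar function $F$ is \emph{slow} if $\max_x\|DF\|=O(n^{-1/2})$.

\paragraph{Entropy production.}
For a positive measure $\mu$ and a function $f>0$, define the following sum over edges of the cube:
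\[
\cE_\mu(f)=\sum_{\{x,x'\}}w_{xx'}\,\Xi(f(x),f(x')),\qquad w_{xx'}=\frac{\mu(x)\mu(x')}{\mu(x)+\mu(x')},\qquad \Xi(a,b)=(a-b)\log\frac ab .
\]
The function $\Xi$ is convex and homogeneous, hence subadditive. With $\delta=|\log(a/b)|$,
\begin{equation}\label{eq:xi}
\Xi(a,b)\asymp\max(a,b)\min(\delta,\delta^2).
\end{equation}
Put $I_\mu(\nu)=\cE_\mu(d\nu/d\mu)$. Along Glauber dynamics, $\frac d{dt}\KL{\nu_t}\mu=-I_\mu(\nu_t)$. The starting point of \cite{LMRRW24} is the consequence
\begin{equation}\label{eq:budget}
\int_0^\infty I_\mu(\nu_t)\,dt\le\log(1/\mu_{\min}).
\end{equation}
Define local fields by $\tanh h_i=\E_\mu[x_i\mid x_{-i}]$ and $\tanh\tilde h_i=\E_\nu[x_i\mid x_{-i}]$, and put $s=\tanh\tilde h-\tanh h$. Computing edge by edge gives $I_\mu(\nu)=\E_\nu\ip{s,\tilde h-h}$. Hence
\[
S_\mu(\nu):=\E_\nu\|s\|^2\le I_\mu(\nu).
\]
We also use the standard bound, valid for any event $E$,
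\begin{equation}\label{eq:event}
\nu(E)\log(1/\mu(E))\le\KL\nu\mu+\log2 .
\end{equation}

\paragraph{The fixed point equations.}
In the spiked Wigner model, put $\theta=\beta\lambda$ and $U(x)=\ip{x,Wx}/n$, and let $J$ be $\beta W$ with its diagonal erased. Both $R$ and $U$ are slow. Define
\[
\mathrm{RS}(\beta,h,q)=\log2+\E\log\cosh(h+\beta\sqrt qZ)+\tfrac{\beta^2}4(1-q)^2 .
\]

\begin{fact}[Guerra; Lata{\l}a--Guerra; see {\cite[Sections 1.3 and A.14]{Tal11}}]\label{fact:guerra}
The expected log-partition function of $\mu_{J,h\sigma}$ is at most $n\,\mathrm{RS}(\beta,h,q)$ for every $q\in[0,1]$. The map $s\mapsto\E\tanh^2(h+\sqrt sZ)/s$ is strictly decreasing.
\end{fact}

Let $q(h)$ be the largest solution of $q=\E\tanh^2(h+\beta\sqrt qZ)$. By Fact~\ref{fact:guerra}, the only other possible solution is $q=0$ when $h=0$. Also, $q(h)$ is continuous in $(\beta,h)$, is nondecreasing in $|h|$, and is the unique minimizer of $\mathrm{RS}(\beta,h,\cdot)$. Put $\mathfrak m(h)=\E\tanh(h+\beta\sqrt{q(h)}Z)$, $q_*=q(\theta r_*)$, and
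\[
e_*(\beta)=\beta(1-q_*^2),\qquad
\bar e(\beta)=\begin{cases}\beta&\beta\le1,\\ 2/\beta-1/\beta^3&\beta\ge1.\end{cases}
\]

\begin{lemma}\label{lem:scalar}
The ratio $\mathfrak m(h)/h$ is strictly decreasing for $h>0$. In particular, any positive solution of $r=\mathfrak m(\theta r)$ equals $r_*$. Moreover:
\begin{enumerate}
\item If $\beta\le1$, then $q(0)=0$, and $r_*>0$ exactly when $\theta>1$.
\item If $\beta>1$, then $\beta(1-q(0)^2)>\bar e(\beta)$.
\item If $1/\lambda<\beta\le\lambda$, then $r_*>0$ and $e_*(\beta)<\bar e(\beta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F(h,s)=\E\tanh(h+\sqrt sZ)$. Since $\tanh''$ is odd and negative on $(0,\infty)$, we have $2\partial_sF=\partial_h^2F<0$ for $h>0$. So $F/h$ decreases in both variables, and $\partial_hF<F/h$. This gives the monotonicity. It also gives $1-q(h)<\mathfrak m(h)/h$, with equality in the limit $h\to0$. Thus $r_*>0$ exactly when $\theta(1-q(0))>1$, and in that case $\theta(1-q_*)<1$.

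For $\beta\le1$, the inequality $\tanh^2y<y^2$ forces $q(0)=0$, which settles that range. For $\beta>1$ we have $q=q(0)>0$. With $Y=\beta\sqrt qZ$, we get $q<\E[Y\tanh Y]=\beta^2q(1-q)$, so $\beta^2(1-q(0))>1$. If also $\beta\le\lambda$, it follows that $r_*>0$ and $\beta^2(1-q_*)<1$. Finally, $\beta(1-q^2)$ decreases in $q$ and equals $\bar e(\beta)$ when $\beta^2(1-q)=1$.
\end{proof}

\section{Properties of locally stationary distributions}

\paragraph{Conditioning and reweighting.}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] If $\mu'$ has local fields $h'$, then $S_{\mu'}(\nu)\le2S_\mu(\nu)+2\E_\nu\|h-h'\|^2$.
\item[(b)] Let $z$ be a noisy observation of $x$, and let $\mu_z,\nu_z$ be the posteriors for the priors $\mu,\nu$. If $x\sim\nu$, then $\E I_{\mu_z}(\nu_z)\le I_\mu(\nu)$.
\item[(c)] Let $0<\zeta\le1$, $p=\E_\nu\zeta$ and $\nu'=\zeta\nu/p$. Then $S_\mu(\nu')\le2S_\mu(\nu)/p+2\max_x\|D\log\zeta\|^2$. If all $|D_i\log\zeta|\le\ell\le1$, then also $I_\mu(\nu')\le CI_\mu(\nu)/p+Cn\ell^2$.
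\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) and the first bound in (c) hold because $\tanh$ is $1$-Lipschitz and reweighting adds $D\log\zeta$ to $\tilde h$. The second bound in (c) follows from \eqref{eq:xi} and $w_{xx'}\le\min(\mu(x),\mu(x'))$. Part (b) is from \cite{LMRRW24}. Its left side is the average of $\cE_{\mu_z}(d\nu/d\mu)$ with $z$ generated from $\mu$, and $w_{xx'}$ is concave in $\mu$.
\end{proof}

\begin{corollary}[Localization]\label{cor:local}
Let $F\ge0$ be slow, with $\liminf_n\nu(F<\eta)>0$ for each $\eta>0$. If $S_\mu(\nu)=o(n)$, then there are distributions $\nu'$ with $S_\mu(\nu')=o(n)$ under which $F\to0$ in probability. If $F=|R-r|$ and $I_\mu(\nu)=o(1)$, we may also require $I_\mu(\nu')=o(1)$.
\end{corollary}
\begin{proof}
Use $\zeta=e^{-LF}$ with $L\to\infty$ slowly enough. Then $p\ge e^{-CL}$ and $\nu'(F>2\eta)\le e^{-L\eta}/\nu(F<\eta)$.
\end{proof}

\paragraph{Passing to continuous space.}
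We use the Hubbard--Stratonovich transformation, as in \cite{BB19}. For $K\succ0$, let
\[
V_K(\varphi)=\tfrac12\ip{\varphi,K^{-1}\varphi}-\sum_i\log\cosh\varphi_i,\qquad \hat\mu_K\propto e^{-V_K}.
\]
If $x\sim\mu_K$ and $\varphi\sim\cN(Kx,K)$, then $\varphi\sim\hat\mu_K$, and $x$ given $\varphi$ has the product law $\mu_{0,\varphi}$. The \emph{score} of a density $\rho$ is $\nabla\log\rho+\nabla V_K$. Let $\mathcal I_K(\rho)$ be its mean squared norm under $\rho$.

\begin{lemma}\label{lem:lift}
Suppose $\|K\|\le C$.
\begin{enumerate}
\item[(a)] If $x\sim\nu$ and $\varphi\sim\cN(Kx,K)$ has law $\rho$, then $\mathcal I_K(\rho)\le I_{\mu_K}(\nu)$.
\item[(b)] If $\varphi\sim\rho$ and $x\sim\mu_{0,\varphi}$ has law $\nu$, then $S_{\mu_K}(\nu)\le C\mathcal I_K(\rho)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the score is $\E[x\mid\varphi]-\tanh\varphi$. Its squared norm is at most $S_{\mu_{0,\varphi}}(\nu_\varphi)$ by Jensen's inequality. Now apply Lemma~\ref{lem:basic}(b).

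For (b), let $F=d\rho/d\hat\mu_K$. Fix $x_{-i}$, and let $p_\pm$ be the conditional probabilities of $x_i$ under $\mu_K$. For $u\in[-1,1]$, let $\gamma_u$ be the density of $\cN(Kx,K)$ with $x_i=u$. Then $d\nu/d\mu_K$ takes the values $f_\pm=\int F\gamma_{\pm1}$, and
\[
s_i=\frac{2p_+p_-(f_+-f_-)}{p_+f_++p_-f_-},\qquad f_+-f_-=\int_{-1}^1\!\int(K\nabla F)_i\,\gamma_u\,d\varphi\,du .
\]
Since $\log\gamma_u+K_{ii}u^2/2$ is affine in $u$, we have $p_+p_-\gamma_u\le C(p_+\gamma_1+p_-\gamma_{-1})$. Therefore $|s_i|\le C\,\E\big[|(K\nabla\log F)_i|\,\big|\,x_{-i}\big]$. Square and sum over $i$.
\end{proof}

\paragraph{Second-order stationarity.}
Let $L_K=\Delta-\nabla V_K\cdot\nabla$. The Bakry--\'Emery form \cite{BGL14}
\[
\Gamma_2^K(F)=\|\nabla^2F\|_F^2+\ip{\nabla F,\nabla^2V_K\nabla F}
\]
gives the second derivative of free energy when mass moves along $\nabla F$.

\begin{lemma}\label{lem:bochner}
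Let $\rho$ be a finite Gaussian mixture with score $s$, and let $F$ have bounded derivatives of orders one to three. Then
\begin{equation}\label{eq:bochner}
\E_\rho\Gamma^K_2(F)=\E_\rho\big[(L_KF)^2+L_KF\,\ip{s,\nabla F}-\ip{s,\nabla^2F\,\nabla F}\big].
\end{equation}
In particular, if $\|\nabla F\|+\|\nabla^2F\|\le C$ and $\mathcal I_K(\rho)=o(1)$, then $\E_\rho\Gamma_2^K(F)\ge-o(1)$.
\end{lemma}
\begin{proof}
Integration by parts gives
\begin{equation}\label{eq:ibp}
\E_\rho\big[G\,L_KH+\ip{\nabla G,\nabla H}\big]=-\E_\rho\big[G\ip{s,\nabla H}\big].
\end{equation}
Bochner's formula says that $\Gamma_2^K(F)=\frac12L_K\|\nabla F\|^2-\ip{\nabla F,\nabla L_KF}$. Apply \eqref{eq:ibp} with $(G,H)=(1,\frac12\|\nabla F\|^2)$ and with $(G,H)=(L_KF,F)$. For the last claim, use $a^2+ab\ge-b^2/4$.
\end{proof}

\section{Warmup: Recovery in nearly linear time}

We work under the assumptions of Theorem~\ref{thm:fast}. Fix $a<a_1<a_2<a_3<1$. Write $m=\ip{v,x}$, $\mu_z=\mu_{A,zv}$ and $\mathsf m(z)=\E_{\mu_z}m$. The function $\mathsf m$ is odd, and $\mathsf m'(z)=\mathrm{Var}_{\mu_z}m$.

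\begin{lemma}\label{lem:response}
There is $c_0=c_0(a_3,B)>0$ such that $\mathsf m(z)\ge\min(c_0z,a_3\sqrt n)$ for $z\ge0$.
\end{lemma}
\begin{proof}
Grothendieck's factorization theorem \cite{Pis12} gives probability vectors $p,p'$ with $|\ip{y,Ay'}|\le2Bn\|\sqrt p\,y\|\|\sqrt{p'}y'\|$ for all $y,y'$. So the set $Q=\{i:p_i,p_i'\le4/n\}$ has size at least $n/2$, and $\|A_{QQ}\|\le8B$.

Let $h=Ax+zv$ and $G=\sum_{i\in Q}v_i(x_i-\tanh h_i)$. Under $\mu_z$, every $\phi$ satisfies
\[
\E[G\phi]=\E\sum_{i\in Q}v_i\sech^2(h_i)D_i\phi.
\]
For $0\le z\le\sqrt n$ we have $\|h\|_1\le(B+1)n$, so $\E[Gm]\ge c$. Next, $D_i\tanh h_j=\sech^2(h_j)A_{ji}+O(A_{ji}^2)$. By the Schur test, this matrix has bounded norm on $Q\times Q$, so $\E G^2\le C$. Since $\E G=0$, Cauchy--Schwarz gives $\mathsf m'\ge c$ on $[0,\sqrt n]$.

Finally, $\mathsf m(z)/\sqrt n=\E\,\tau(\tanh(z/\sqrt n+\sigma Ax))\ge a_3$ once $z\ge C\sqrt n$. Monotonicity covers the remaining values of $z$.
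\end{proof}

Take $\theta_0=a_3/(a_2c_0)$. Let $\tilde\pi=e^{\theta m^2/2}\mu_A$, which is an \emph{unnormalized} version of the stationary law. For the rest of this section, $\int$ and $\cE$ refer to $\tilde\pi$.

\begin{lemma}\label{lem:static}
Let $G>0$ satisfy $\int G\le1$ and $\int_{|R|>a_1}G\le n^{-2}\int G$. Then
\[
\int G\,(1+m^2+\log_+G)\le C\Lambda^2\,\cE(G).
\]
\end{lemma}
\begin{proof}
By homogeneity we may assume that $\nu=G\tilde\pi$ is a probability measure. Its entropy production is $I=\cE(G)$. Observe $z=\theta m+\sqrt\theta Z$, as in the restricted Gaussian dynamics used by \cite{LMRRW24}. The stationary law has posterior $\mu_z$. So \eqref{eq:mlsi} and Lemma~\ref{lem:basic}(b) give $\E\KL{\nu_z}{\mu_z}\le\Lambda I$.

We have $\cE_{\mu_z}(e^{tm})\le4t^2\E_{\mu_z}e^{tm}$. By Herbst's argument, $m$ is subgaussian under $\mu_z$ with variance proxy $8\Lambda$. Hence
\[
\E\big(\mathsf m(z)-\E[m\mid z]\big)^2\le16\Lambda\,\E\KL{\nu_z}{\mu_z}\le16\Lambda^2I.
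\]
On the other hand, $\E[zm]=\E z^2/\theta-1$. By Lemma~\ref{lem:response}, $z\,\mathsf m(z)\ge(a_3/a_2)z^2/\theta$ for $|z|\le a_2\theta\sqrt n$. The other values of $z$ contribute $o(1)$ to $\E z^2$. So $\E[z(\mathsf m(z)-m)]\ge c\,\E z^2$. Cauchy--Schwarz now gives
\[
\theta+\theta^2\E m^2=\E z^2\le C\Lambda^2I.
\]
Lastly, $\log(d\mu_z/d\mu_A)\le zm$ and $\tilde\pi\ge\mu_A$. By convexity of KL,
\[
\E_\nu\log_+G\le1+\KL\nu{\mu_A}\le1+\E\KL{\nu_z}{\mu_z}+\E[zm]\le C\Lambda^2I.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Let $f=d\nu_t/d\tilde\pi$ and $u=\log f$. Define
\[
\Theta(u)=\int_0^u\frac{ds}{2+|s|},\qquad\Phi(f)=\int_0^f\Theta(\log s)\,ds .
\]
Then $|\Phi(f)|\le Cf\log(2+|u|)$ and $\E_{\nu_t}|u|\le Cn$. By Jensen's inequality, $|\int\Phi(f)|\le C\log n$. Let primes denote values at the other end of an edge. Then
\[
\mathcal D_t:=-\frac d{dt}\int\Phi(f)=\sum_{\{x,x'\}}w_{xx'}\,\mathsf d_{xx'},\qquad \mathsf d=(f-f')(\Theta(u)-\Theta(u')).
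\]
Consequently $\int_0^\infty\mathcal D_t\,dt\le C\log n$.

Fix $0<\eta<1/2$. Let $\eps=\eta\Lambda^{-5}$, and let $L\ge2$ be chosen below. We apply Lemma~\ref{lem:static} to $G=g+g_0$, where
\[
g=\frac{f\exp\big(-(|m|-a\sqrt n)_+/\sqrt L\big)}{L+|u|+m^2},\qquad g_0=\eps e^{-\theta m^2/2}.
\]
Consider an edge with $u\ge u'$. With $\ell=C/\sqrt{nL}$, we have
\[
\tfrac12(u-u')-\ell\le\log\frac g{g'}\le2(u-u')+\ell,\qquad \Theta(u)-\Theta(u')\ge\tfrac12\min\Big(1,\frac{u-u'}{2+|u|}\Big).
\]
Put $\gamma=\frac12\min(g_0,g_0')$, so that $\gamma\ge cg_0$. Subadditivity gives
\[
\Xi(G,G')\le\Xi(g+\gamma,g'+\gamma)+2\,\Xi(g_0,g_0').
\]
If $u-u'\le1$, the first term is at most $\Xi(g,g')\le C\mathsf d+Cg\ell^2$. Otherwise it is at most
\[
g\min\big(3(u-u'),\log(1+g/\gamma)\big)\le C\log(1/\eps)\,g\min(u-u',1+|u|+m^2)\le C\log(1/\eps)\,\mathsf d .
\]
Also $\cE(g_0)\le C\eps\,\E_{\mu_A}(1+m^2)\le C\eps\Lambda$. Summing over edges,
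\[
\cE(G)\le C\log(1/\eps)\mathcal D_t+\frac CL\int g+C\eps\Lambda .
\]
Choose $L$ to be a large constant times $\Lambda^2$. The hypotheses of Lemma~\ref{lem:static} hold, because $\eps\le\int G\le1$ and $\int_{|R|>a_1}G\le e^{-c\sqrt n/\Lambda}+e^{-cn/\Lambda}$. The middle term above can then be absorbed, which leaves
\[
\int G(1+m^2+\log_+G)\le C\Lambda^2\big(\log(1/\eps)\mathcal D_t+\eps\Lambda\big).
\]
On $\{|R|\le a\}$, the inequality $\log y\le y/2$ gives $f=g(L+|u|+m^2)\le2g(L+m^2+|\log g|)$. Moreover, $g|\log g|\le G\log_+G+g\log(1/g_0)+g_0$. Combining these bounds,
\[
\nu_t(|R|\le a)\le C_\eta\Lambda^5\mathcal D_t+C\eta\log(1/\eta).
\]
Average over $t\in[0,T]$, let $n\to\infty$, and then let $\eta\to0$.
\end{proof}

\section{Locally stationary distributions of the SK model}\label{sec:sk}

We place the pairs $(\sigma,W)$ for all $n$ on one probability space. The statements of this section hold almost surely, simultaneously for all $\beta>0$ and all sequences of distributions, and along any subsequence of $n$. In particular, $\|J\|\to2\beta$ and $\|J-\beta W\|\to0$.

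\subsection{From local stationarity to the TAP equations}

Call a matrix \emph{negligible} if its Frobenius norm is $o(\sqrt n)$. Call it \emph{flat} if its operator norm is bounded and the fourth powers of its entries sum to $o(n)$. For diagonal matrices $d_j$, define \emph{words} of degree $k$ by $[d_0]=d_0$, $[d_0,d_1]=d_0Jd_1$ and
\[
[d_0,\dots,d_k]=d_0\big(J[d_1,\dots,d_k]-\beta^2\tau(d_1)[d_2,\dots,d_k]\big).
\]

\begin{lemma}[cf.\ {\cite[Lemma 3.1]{OAI26a}}]\label{lem:words}
The following hold uniformly over all $d_j,d_j'$ with entries bounded by a constant. Words of fixed positive degree are flat. Up to a negligible error,
\[
\diag\big([d_0,\dots,d_k][d_0',\dots,d_l']^\top\big)=\one_{k=l}\;d_0d_0'\prod_{j=1}^k\beta^2\tau(d_jd_j').
\]
\end{lemma}
\begin{proof}
First fix the $d_j,d_j'$. Replace $J$ by its projection onto the operator norm ball of radius $3\beta$. Let $P$ be the product inside $\diag$, and let $P_0$ be the right side. A single word is the case $l=0$.

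The matrix $P$ is $O(1)$-Lipschitz in $J$ for the Frobenius norm, so each entry is subgaussian at scale $n^{-1/2}$. Off-diagonal entries have mean zero, by conjugation with sign matrices. Thus $\E\sum_{i\ne j}P_{ij}^4=O(1)$ and $\E\|\diag P-\E\diag P\|_F^2=O(1)$.

By Voiculescu's theorem \cite[Section 5.4]{AGZ10}, $J$ is asymptotically semicircular and free from bounded deterministic matrices. So for bounded diagonal $d$, the value of $\E\tau(dP)$ is a sum over noncrossing pairings of the copies of $J$, up to $o(1)$. The subtractions in a word cancel exactly the pairings that match two copies within that word. Only the fully nested pairing survives, and it gives $\tau(dP_0)$. Taking $d=\E\diag P-P_0$ shows that this matrix is negligible.

Finally, $(\sum_{i\ne j}P_{ij}^4)^{1/4}$ and $\|\diag P-P_0\|_F$ are $O(1)$-Lipschitz in $J$. They exceed their means by $n^{1/8}$ with probability at most $e^{-cn^{5/4}}$. Take a union bound over a $1/n$-net of the diagonal matrices, which has size $e^{O(n\log n)}$.
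\end{proof}

Given a field $y$ and a configuration $x$, set $m^0=x$, $b_0=0$ and $y^1=y+Jx$. For $k\ge1$, define
\begin{equation}\label{eq:amp}
m^k=\tanh y^k,\qquad c^k=\sech^2y^k,\qquad b_k=\beta^2\tau(c^k),\qquad y^{k+1}=y+Jm^k-b_km^{k-1}.
\end{equation}
Informally, $m_i^k$ is the mean of $x_i$ after everything within distance $k-1$ of $i$ has been resampled.

\begin{proposition}\label{prop:cavity}
Let $(x,y,\omega)$ be random, with $\omega\in[-1,1]^n$ and $\E\|y\|^2=O(n)$. Suppose that
\[
\E\,S_{\mu_{J,y}}\big(\mathrm{Law}(x\mid y,\omega)\big)=o(n).
\]
Let the random measure $\mathcal L$ be a limit in distribution of the empirical laws of $(\omega_i,x_i,y_i^1,y_i^2,\dots)$. For almost every $\mathcal L$, a sample $(\Omega,X,Y^1,Y^2,\dots)\sim\mathcal L$ has the following properties, where $q_k=\E\tanh^2Y^k$ and $b_k=\beta^2(1-q_k)$.
\begin{enumerate}
\item[(a)] $\E[X\mid Y^k,\Omega]=\tanh Y^k$.
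\item[(b)] Given $(X,Y^{k+1},\Omega)$, the law of $Y^1$ is $\cN(Y^{k+1}+b_kX,\,b_k)$.
\item[(c)] $\E(\tanh Y^k-\tanh Y^{k+1})^2=q_k-q_{k+1}$.
\item[(d)] $(X,Y^k)$ converges in law to a pair $(X,Y)$ satisfying Plefka's condition $\beta^2\E\sech^4Y\le1$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: Jacobians.}
Apply a function with bounded first and second derivatives coordinatewise to vectors $u^\alpha(x)$ whose Jacobians have bounded norm. The chain rule holds with an error whose $(i,j)$ entry is $O(\sum_\alpha(D_ju_i^\alpha)^2)$. The error has bounded norm by the Schur test, and it is negligible if the $Du^\alpha$ are flat. Using $x$ as a further argument adds a bounded diagonal matrix. Using a slow scalar adds a matrix of Frobenius norm $O(1)$. The average of a bounded vector with bounded Jacobian is slow.

By induction on \eqref{eq:amp}, it follows that each $b_k$ is slow, each $Dy^k$ is flat, and
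\begin{equation}\label{eq:jac}
Dy^k=[1,c^{k-1},\dots,c^1,1]+\text{negligible}.
\end{equation}
The word here has degree $k$.

\emph{Step 2: Integration by parts.}
A \emph{test function} is a vector $\phi(x,y,\omega)$ with $\|\phi\|+\|D\phi\|_F=O(\sqrt n)$ uniformly. Consider a vector $f$ and a matrix $A$ of bounded norm, both functions of $(x,y,\omega)$. Write $f\sim A$ if
\[
\E\ip{f,\phi}=\E\ip{A,D\phi}_F+o(n)\quad\text{for all test functions }\phi.
\]
This relation is linear. It tolerates errors in $f$ or $A$ of expected Euclidean or Frobenius norm $o(\sqrt n)$. We use four rules.
\begin{enumerate}
\item[(R1)] $x-m^1\sim c^1$.
\item[(R2)] If $f\sim A$, then $Jf\sim JA$.
\item[(R3)] Suppose that $f\sim A$, that $\psi$ has bounded entries and bounded Jacobian, and that $A$ or $D\psi$ is flat. Then $\psi f-\diag(A\,D\psi^\top)\sim\psi A$. In particular, $bf\sim bA$ for slow $b$.
\item[(R4)] If $f\sim A$ and $\tau(f)$ is slow, then $\tau(f)\to0$ in probability.
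\end{enumerate}
For (R1), condition on $(x_{-i},y,\omega)$. The $i$th terms of the two sides differ by at most $\E|s_i|(|\phi_i|+2|D_i\phi_i|)$, and these errors sum to $o(n)$. For (R2), test with $J\phi$. For (R3), test with $\psi\phi$ and use
\[
D_j(\psi_i\phi_i)=\psi_iD_j\phi_i+\phi_iD_j\psi_i-2x_jD_j\psi_i\,D_j\phi_i .
\]
The last term contributes $o(n)$, by H\"older's inequality with exponents $4,4,2$. For (R4), test with $\tau(f)\one$.

\emph{Step 3: A scalar identity.}
For $0\le b\le\beta^2$, define
\[
\Psi_b(h,y)=\frac{w(h-y)}{\cosh h\cosh y},\qquad w(u)=\int_0^1\cosh(su)\,e^{b(1-s^2)/2}\,ds .
\]
This function and all its derivatives are bounded. Since $uw-bw'=\sinh u$, we have
\begin{equation}\label{eq:scalar}
x-\tanh y=(1+b\Psi_b)(x-\tanh h)+(h-y-bx)\Psi_b-b\,\partial_h\Psi_b .
\end{equation}
Suppose $X=\pm1$ has mean $\tanh y$, and $H\sim\cN(y+bX,b)$. Then $\E[X\mid H]=\tanh H$, and
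\begin{equation}\label{eq:means}
\E\Psi_b(H,y)=\sech^2y=\E\big[(1+b\Psi_b(H,y))\sech^2H\big].
\end{equation}
The first equality holds because $H$ has density $e^{-b/2}\cosh h/\cosh y$ relative to $\cN(y,b)$. For the second, multiply \eqref{eq:scalar} by $X$ and take expectations. The last two terms cancel by Gaussian integration by parts.

\emph{Step 4: Induction.}
Put $f_k=x-m^k$, $\Psi^{k+1}=\Psi_{b_k}(y^1,y^{k+1})$, $a_1=c^1$ and $a_{k+1}=(1+b_k\Psi^{k+1})c^1$. Starting from $A_0=B_0=0$ and $\Psi^1=c^1$, define
\[
A_k=a_k+\Psi^kB_{k-1},\qquad B_k=JA_k-\beta^2\tau(\Psi^k)A_{k-1}.
\]
Then $A_k$ is a sum of words of degrees $0,\dots,k-1$, and $B_k$ is obtained by prepending the letter $1$ to each of them. So $B_k$ is flat, has degrees $1,\dots,k$, and has degree-one part $[1,a_k]$. We claim that
\[
f_k\sim A_k,\qquad \beta^2\tau(a_k)-b_k\to0,\qquad\beta^2\tau(\Psi^k)-b_k\to0,
\]
where the limits are in probability. For $k=1$ this is (R1).

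Assume the claim up to $k$. By (R2) and (R3),
\[
g_k:=y^1-y^{k+1}-b_kx=Jf_k-b_kf_{k-1}\sim B_k .
\]
Let $\psi$ be a bounded function of $(y^1,y^{k+1},x,\omega,b_k)$ with bounded derivatives, applied coordinatewise. Let $\partial_h$ denote the derivative in its first argument. Lemma~\ref{lem:words} and \eqref{eq:jac} give $\diag(B_kD\psi^\top)=\beta^2\tau(a_k)\partial_h\psi$ up to a negligible error. The dependence on $y^{k+1}$ contributes nothing, because its word has degree $k+1$. By (R3),
\begin{equation}\label{eq:stein}
g_k\psi-b_k\partial_h\psi\sim\psi B_k,\qquad\text{and}\qquad\psi f_1\sim\psi c^1\ \text{ if $\psi$ has no argument $x$.}
\end{equation}
Take $\psi=\Psi^{k+1}$ in the first relation and $\psi=1+b_k\Psi^{k+1}$ in the second, and add them. By \eqref{eq:scalar}, we get $f_{k+1}\sim A_{k+1}$.

Next, apply (R4) to \eqref{eq:stein} for a countable dense family of compactly supported $\psi$. The first relation becomes Stein's characterization of the Gaussian law in (b). The second becomes $\E[X\mid Y^1,Y^{k+1},\Omega]=\tanh Y^1$, which includes (a) at level one. By (b), observing $Y^1$ multiplies the odds of $X=1$ by $e^{2(Y^1-Y^{k+1})}$. This gives (a) at level $k+1$. The two remaining parts of the claim now follow from \eqref{eq:means}.

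\emph{Step 5: Convergence.}
Apply (R3) and (R4) to $f_k\sim A_k$ with $\psi=m^{k+1}$. The degrees do not match, so $\E[(X-\tanh Y^k)\tanh Y^{k+1}]=0$. Together with (a), this gives (c).

Thus $b_k$ increases to a limit. Taking characteristic functions in (b), conditionally on $X$, shows that $(X,Y^k)$ converges in law. It also shows that $(X,Y^k)$ has the law of $(X,Y(\Delta_k))$. Here $\Delta_k=b_k-b_{k-1}$ and $Y(u)=Y^{k+1}+uX+\mathsf B_u$, for an independent Brownian motion $\mathsf B$. The posterior mean $\tanh Y(u)$ is a martingale with quadratic variation $\sech^4Y(u)\,du$. Therefore
\[
\Delta_{k+1}=\beta^2(q_k-q_{k+1})=\beta^2\int_0^{\Delta_k}\E\sech^4Y(u)\,du .
\]
The $\Delta_k$ are positive and summable, and their successive ratios tend to $\beta^2\E\sech^4Y$. This proves (d).
\end{proof}

\subsection{Approximate TAP solutions are Gaussian}

In this subsection we restore the diagonal, so that $J=\beta W$. This changes the residuals below by $o(\sqrt n)$.

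\begin{lemma}\label{lem:det}
Fix $d_0>0$, and let $\delta>0$ be small. For all large $n$, suppose that $d\in[0,1]^n$ and $b\in\R$ satisfy
\[
\tau(d)\ge d_0,\qquad \beta^2\tau(d^2)\le1+\delta^4,\qquad |b-\beta^2\tau(d)|\le\delta^4.
\]
Then there is $K\succ0$ with $\|K\|\le C\delta^{-3}$ and $\frac1n\log\det K\ge-b^2/(2\beta^2)-C\delta$, such that $(\Id+(b-J)d)K$ is within $C\delta\sqrt n$ of a contraction in Frobenius norm. Here $C$ does not depend on $\delta$.
\end{lemma}
\begin{proof}
In view of the bound on $\|K\|$, we may round the entries of $d$ to positive multiples of $\delta^4$ and assume $b=\beta^2\tau(d)$. Put
\[
H=d^{-1}+b-J,\qquad G=\tau\Big(\frac d{1-\mathrm i\delta d}\Big),\qquad z=b+\mathrm i\delta-\beta^2G .
\]
Then $|\Real z|\le C\delta^2$, and $\Imag z=\delta\big(1-\beta^2\tau(d^2/(1+\delta^2d^2))\big)\ge c\delta^3$. By construction,
\[
G=\tau\big((d^{-1}+b-z-\beta^2G)^{-1}\big).
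\]
By Pastur's theorem \cite{Pas72}, this equation has a unique solution in the upper half-plane, and $\tau((H-z)^{-1})$ equals that solution up to $o(1)$. Integrating this statement in the spectral parameter from infinity gives
\[
\tfrac1n\log|\det(H-z)|=\tau\big(\log|d^{-1}+b-z-\beta^2G|\big)+\tfrac{\beta^2}2\Real G^2+o(1).
\]
Both random quantities are $O_\delta(n^{-1/2})$-Lipschitz in $J$. So a constant deviation has probability $e^{-\Omega(n^2)}$, and both estimates hold simultaneously for the $e^{O(n)}$ choices of $d$.

Let $N=(H-z)d$. The matrix $N^*N=d((H-\Real z)^2+(\Imag z)^2)d$ is real, and we set $K=(N^*N)^{-1/2}$. Then
\[
-\tfrac1n\log\det K=\tau(\log|1-\mathrm i\delta d|)+\tfrac{\beta^2}2\Real G^2+o(1)=\frac{b^2}{2\beta^2}+O(\delta).
\]
Moreover, $(H-\Real z)dK$ is a contraction, $\|dK\|\le1/\Imag z$, and
\[
\|dK\|_F^2=n\,\frac{\Imag G+o(1)}{\Imag z}\le\frac{Cn}{\delta^2}.
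\]
Since $Hd=\Id+(b-J)d$ and $|\Real z|\le C\delta^2$, the Frobenius estimate follows. The norm bound follows from $K=HdK-(b-J)dK$.
\end{proof}

Given $h\in\R$ and a random variable $Y$ with law $p$ and finite variance, define
\[
q=\E\tanh^2Y,\quad b=\beta^2(1-q),\quad \kappa=\beta^2\E\sech^4Y,\quad \alpha=\E[(Y-h)\tanh Y],\quad t=\frac{\alpha-bq}{2q}.
\]
The TAP residual of $y\in\R^n$ is $F(y)=y-h\one+(b-J)\tanh y$.

\begin{proposition}\label{prop:tap}
Suppose that a sequence of vectors $y\in\R^n$ has $\|F(y)\|=o(\sqrt n)$, and that its empirical laws converge weakly to $p$. Assume $q>0$ and $\kappa\le1$, and assume that $t\le0$ or $\kappa+t<1$. Then $t=0$ and $p=\cN(h,\beta^2q)$.
\end{proposition}
\begin{proof}
Let $s=\beta^2q$ and $\mathsf K=\KL p{\cN(h,s)}$. Let $\gamma_s$ be the density of $\cN(0,s\,\Id)$.

\emph{Step 1: $\mathsf K\le t^2/\beta^2$.}
Fix a triple $(\beta,h,p)$ with $q>0$, $\kappa\le1$ and $\mathsf K>t^2/\beta^2+3\eta$ for some $\eta>0$. A small residual forces $\|y\|\le C_0\sqrt n$. Let $\mathcal Y$ be the set of $y$ with $\|y\|\le2C_0\sqrt n$ whose empirical law lies in a small closed neighborhood of $p$. Consider
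\[
\mathcal Z=\int_{\mathcal Y}\gamma_{\eps^2}(F(y))\,dy .
\]
For fixed $y$ and $m=\tanh y$, the vector $Jm$ is Gaussian with covariance $\frac{\beta^2}n(\|m\|^2\Id+mm^\top)$. Put $u=y-h\one+bm$. If the neighborhood and $\eps$ are small enough, then up to a factor $e^{\pm\eta n/2}$, the expectation of the integrand is
\[
\gamma_s(u)\exp\Big(\frac{\ip{u,m}^2}{4sqn}\Big)\approx\gamma_s(y-h\one)\exp\Big(n\Big[\frac{(\alpha+bq)^2}{4sq}-\frac{2\alpha b+b^2q}{2s}\Big]\Big).
\]
The bracket equals $t^2/\beta^2-b^2/(2\beta^2)$. By Sanov's theorem and lower semicontinuity of KL,
\begin{equation}\label{eq:first}
\E\mathcal Z\le\exp\big(-n[b^2/(2\beta^2)+2\eta]\big).
\end{equation}

Now suppose that some $y^0$ has $\|F(y^0)\|\le\eps^2\sqrt n$ and empirical law sufficiently close to $p$. Take $K$ from Lemma~\ref{lem:det} with $d=\sech^2y^0$. Substituting $y=y^0+\eps Kg$, with $g$ standard Gaussian, gives
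\[
\mathcal Z=\det K\cdot\E_g\Big[\one_{y\in\mathcal Y}\exp\Big(\frac{\|g\|^2}2-\frac{\|F(y)\|^2}{2\eps^2}\Big)\Big].
\]
We have $\E\sum_i(Kg)_i^4\le3n\|K\|^4$. So Taylor expansion shows that, with probability at least $1/2$, we have $y\in\mathcal Y$, $\|g\|\le2\sqrt n$ and
\[
\|F(y)\|/\eps\le\|g\|+(C\delta+C_\delta\eps)\sqrt n .
\]
Choosing $\delta$ and then $\eps$ small, we get $\mathcal Z\ge\exp(-n[b^2/(2\beta^2)+\eta])$. By \eqref{eq:first}, Markov's inequality and Borel--Cantelli, almost surely no such $y^0$ exists for large $n$.

This also rules out sequences as in the statement for all triples near $(\beta,h,p)$. The offending triples form a separable metric space, so countably many such neighborhoods cover them.

\emph{Step 2: A lower bound on $\mathsf K$.}
Our assumptions give $t<1$, so $y\mapsto y-t\tanh y$ is a diffeomorphism. The image of $p$ under this map has nonnegative divergence from $\cN(h,s)$. Writing $d=\sech^2Y$ and changing variables, this says that
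\[
\mathsf K\ge\frac{2t\alpha-t^2q}{2s}+\E\log(1-td)=\frac{3t^2}{2\beta^2}+\E[\log(1-td)+td].
\]
Together with Step 1, we obtain
\[
\frac{t^2}{2\beta^2}\le\E[-\log(1-td)-td].
\]
If $t<0$, the right side is strictly less than $\kappa t^2/(2\beta^2)$. If $0<t<1-\kappa$, it is at most $\frac\kappa{1-t}\cdot\frac{t^2}{2\beta^2}$. Both cases are impossible. Hence $t=0$, and then $\mathsf K=0$.
\end{proof}

\subsection{Correlation, energy and entropy}

\begin{lemma}\label{lem:gauss}
In Proposition~\ref{prop:cavity}, take $y=h\one$ and put $e=\E[X(Y^1-h)]/\beta$. If $\beta\le1$ or $e<\bar e(\beta)$, then $Y\sim\cN(h,\beta^2q)$ and $e=\beta(1-q^2)$, where $q=\E\tanh^2Y$.
\end{lemma}
\begin{proof}
Almost every $\mathcal L$ is a limit of the empirical laws of deterministic configurations. For these configurations,
\[
F(y^{k+1})=J(m^k-m^{k+1})+bm^{k+1}-b_km^{k-1}.
\]
Let $k\to\infty$ slowly with $n$. By (c) and (d), we obtain vectors with residual $o(\sqrt n)$ whose limiting law is that of $Y$, and $\kappa\le1$. By (a) and (b), $\beta e=\alpha+b$.

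If $q=0$, then $Y=0$, and the small residual forces $h=0$, so the claim holds. Otherwise $\kappa<b$ and $t=(\beta e-\beta^2(1-q^2))/(2q)$. By Proposition~\ref{prop:tap}, it suffices to prove $b+t\le1$.

If $\beta\le1$, pair the residual with $\tanh y$ and use $\|J\|\to2\beta$. This gives $\alpha+bq\le2\beta q$, that is, $b+t\le\beta$.

If $\beta>1$, the hypothesis on $e$ says that $\beta^3(\beta-e)>(\beta^2-1)^2$. By the AM--GM inequality,
\[
b+t=\beta^2-\frac{\beta^2q}2-\frac{\beta(\beta-e)}{2q}\le\beta^2-\sqrt{\beta^3(\beta-e)}<1.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:classify}
Let $\beta_n\to\beta>0$ and $S_{\pi_{\beta_n}}(\nu)=o(n)$. Let $(r,e)$ lie in the support of a limiting law of $(R,U)$ under $\nu$. Then one of the following holds:
\begin{enumerate}
\item $(|r|,e)=(r_*,e_*)$;
\item $\beta\le1$ and $(r,e)=(0,\beta)$;
\item $\beta>1$ and $e\ge\bar e(\beta)$.
\end{enumerate}
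\end{corollary}
\begin{proof}
Conjugating $W$ by $\sigma$ preserves its law, so we may assume $\sigma=\one$. By Corollary~\ref{cor:local}, we may assume $(R,U)\to(r,e)$ in probability. Lemma~\ref{lem:basic}(a) then gives $S_{\mu_{J,\theta r\one}}(\nu)=o(n)$. Unless the third case holds, Lemma~\ref{lem:gauss} applies with $h=\theta r$. Since $r=\E X=\E\tanh Y$, the pair $(r,q)$ solves \eqref{eq:rs}, and $e=\beta(1-q^2)$. Lemma~\ref{lem:scalar} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:null}
If $\beta\le1$ and $S_{\mu_J}(\nu)=o(n)$, then $\|\E_\nu x\|^2=o(n)$ and $\KL\nu{\mu_J}=o(n)$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:gauss} with $h=0$ and $\omega=\E_\nu x$. Since $q(0)=0$, we get $Y=0$. By (a), $\E[X\Omega]=0$, which is the first claim. We also get $U\to\beta$. By (b), the empirical law of $(x_i,(Jx)_i)$ tends to that of $(X,\beta^2X+\beta Z)$, with $X$ uniform.

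For the second claim we use an area argument, as in \cite{DAM17}. Let $y=tx+\sqrt t g$ with $g$ standard Gaussian, and let $\omega=\E[x\mid y]$. The I-MMSE formula \cite{GSV05} expresses the Shannon entropy as
\[
\mathrm{Ent}(\nu)=\frac12\int_0^\infty\E\|x-\omega\|^2dt.
\]
Fix $t$. Conditioning on $y$ adds $y_i$ to both $h_i$ and $\tilde h_i$, which multiplies $|s_i|$ by at most $e^{2|y_i|}$. So Proposition~\ref{prop:cavity} applies, now with $Y^1=(t+\beta^2)X+\sqrt{t+\beta^2}Z$. By (b), $(X,Y)$ has the law of $(X,\gamma X+\sqrt\gamma Z)$, where
\[
\gamma=t+\beta^2\mathsf q(\gamma),\qquad\mathsf q(\gamma)=\E\tanh^2(\gamma+\sqrt\gamma Z).
\]
Since $\mathsf q'(\gamma)=\E\sech^4(\gamma+\sqrt\gamma Z)<1$ for $\gamma>0$, this relation is an increasing bijection between $t$ and $\gamma$. By (a), $\E(X-\Omega)^2\ge1-q_k$ for every $k$, and $q_k\to\mathsf q(\gamma)$. Fatou's lemma gives
\[
\liminf\frac{\mathrm{Ent}(\nu)}n\ge\frac12\int_0^\infty(1-\mathsf q)(1-\beta^2\mathsf q')\,d\gamma=\log2-\frac{\beta^2}4 .
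\]
By Markov's inequality, the log-partition function of $\mu_J$ is at most $n(\log2+\beta^2/4+o(1))$. To obtain $\KL\nu{\mu_J}$, subtract the entropy and the energy $\frac12\E\ip{x,Jx}=n\beta^2/2+o(n)$.
\end{proof}

\section{Weak recovery at the threshold}\label{sec:recovery}

\subsection{The uninformative state is a strict saddle}

\begin{proposition}\label{prop:saddle}
Fix $\beta\le1$ with $\theta=\beta\lambda>1$. Almost surely, no sequence of distributions, along any subsequence of $n$, satisfies both $I_{\pi_\beta}(\nu)=o(1)$ and $\E_\nu R^2=o(1)$.
\end{proposition}
\begin{proof}
Suppose that $\nu$ is such a sequence. Let $K_0=J+4\,\Id$, $K=K_0+\theta vv^\top$ and $\xi(\varphi)=K_0^{-1}\varphi$. By the Sherman--Morrison formula,
\begin{equation}\label{eq:rankone}
V_K=V_{K_0}-\frac\varkappa2\ip{v,\xi}^2,\qquad\varkappa=\frac\theta{1+\theta\ip{v,K_0^{-1}v}} .
\end{equation}
Let $\rho$ be the law of $\varphi\sim\cN(Kx,K)$ for $x\sim\nu$, and let $k=\tau(K_0^{-1})$. We claim that
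\begin{equation}\label{eq:four}
\mathcal I_K(\rho)=o(1),\quad\mathcal I_{K_0}(\rho)=o(n),\quad\E_\rho\|\xi\|^2=(1+k)n+o(n),\quad\KL\rho{\hat\mu_{K_0}}=o(n).
\end{equation}
The first bound is Lemma~\ref{lem:lift}(a). The next two follow from \eqref{eq:rankone} and the representation
\[
\xi=x+\theta\ip{v,x}K_0^{-1}v+K_0^{-1}K^{1/2}g,
\]
where $g$ is standard Gaussian. For the last, the chain rule gives $\KL\rho{\hat\mu_{K_0}}\le\KL\nu{\mu_J}+C(1+\E\ip{v,x}^2)$. This is $o(n)$ by Lemma~\ref{lem:basic}(a) and Corollary~\ref{cor:null}.

\emph{Step 1: The dynamics without the spike decorrelates.}
Let $P_t$ be the semigroup generated by $L_{K_0}$, and fix $\eta\in(0,1)$. Under any smooth density $\rho'$, the score has mean $\E\xi-\E\tanh\varphi$. So Lemma~\ref{lem:lift}(b) and Corollary~\ref{cor:null} give, for large $n$,
\[
\|\E_{\rho'}\xi\|^2\le\eta n+C_\eta\,\mathcal I_{K_0}(\rho').
\]
We apply this with $\rho'=P_t(\varphi,\cdot)$. We have
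\[
\int_1^\infty\mathcal I_{K_0}(P_t(\varphi,\cdot))\,dt\le\KL{P_1(\varphi,\cdot)}{\hat\mu_{K_0}}\le C(n+\|\varphi\|^2).
\]
The last step compares the diffusion with Brownian motion by Girsanov's theorem, using $\|\nabla V_{K_0}(\varphi)\|\le C\|\varphi\|$. Hence there is an integer $N=N(\eta)$ such that
\[
\bar\xi=\frac1N\int_1^{N+1}P_t\xi\,dt\qquad\text{satisfies}\qquad\E_\rho\|\bar\xi\|^2\le2\eta n .
\]
Define
\[
u=\frac1N\int_1^{N+1}\!\int_0^tP_s\xi\,ds\,dt,\qquad\text{so that}\qquad-L_{K_0}u=\xi-\bar\xi .
\]
For each $N$, the map $u:\R^n\to\R^n$ depends on $J$ but not on $v$.

\emph{Step 2: Derivatives of $u$.}
Let $\mathcal J_{s,t}$ be the Jacobian of the diffusion flow from time $s$ to time $t$, with the noise held fixed. Its norm is at most $e^{C(t-s)}$. The second derivative of the flow is
\[
-\int_0^t\mathcal J_{s,t}\,\nabla^3V_{K_0}(\varphi_s)[\mathcal J_{0,s}\,\cdot\,,\mathcal J_{0,s}\,\cdot\,]\,ds .
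\]
The tensor $\nabla^3V_{K_0}$ is diagonal with bounded entries. It follows that $\|\nabla u\|\le C_N$, and that contracting any one index of $\nabla^2u$ with a unit vector leaves a matrix of Frobenius norm at most $C_N$. Third derivatives are bounded in the same way.

\emph{Step 3: Replacing $v$ by a trace.}
For $a\in\R^n$, consider the quadratic forms
\[
Q_1(a)=\Gamma_2^{K_0}(\ip{a,u}),\qquad Q_2(a)=\ip{\nabla\ip{a,\xi},\nabla\ip{a,u}} .
\]
They depend only on $(J,\varphi)$, and by Step 2 their norms are at most $C_N$. The Hanson--Wright inequality \cite{RV13} gives, for each $\varphi$ and $\eps>0$,
\[
\Pr_\sigma\big(|Q_j(v)-\tau(Q_j)|>\eps\big)\le2e^{-cn}.
\]
Integrate over $\varphi\sim\hat\mu_{K_0}$, and apply Markov's inequality and Borel--Cantelli. Almost surely, for all $N$ and rational $\eps$, the exceptional $\varphi$ eventually have $\hat\mu_{K_0}$-measure at most $e^{-cn/2}$. By \eqref{eq:event} and \eqref{eq:four}, they have $\rho$-measure $o(1)$. So $\E_\rho Q_j(v)=\E_\rho\tau(Q_j)+o(1)$. Hanson--Wright also gives $\ip{v,K_0^{-1}v}=k+o(1)$.

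\emph{Step 4: Negative curvature.}
Work with $K_0$. Sum \eqref{eq:bochner} over $F=u_i$, and sum \eqref{eq:ibp} over $(G,H)=(\xi_i,u_i)$. By Step 2, the terms containing the score total at most $C_N\sqrt{n\,\mathcal I_{K_0}(\rho)}=o(n)$. Therefore
\[
\E_\rho\tau(Q_1)=\tfrac1n\E_\rho\|\xi-\bar\xi\|^2+o(1),\qquad\E_\rho\tau(Q_2)=\tfrac1n\E_\rho\ip{\xi,\xi-\bar\xi}+o(1).
\]
Both equal $1+k+O(\sqrt\eta)$, with a constant independent of $N$. Now let $F=\ip{v,u}$. By \eqref{eq:rankone}, $\Gamma_2^K(F)=Q_1(v)-\varkappa Q_2(v)^2$. Jensen's inequality gives
\[
\E_\rho\Gamma_2^K(F)\le(1+k)-\frac{\theta(1+k)^2}{1+\theta k}+O(\sqrt\eta)\le-\frac{\theta-1}\theta+O(\sqrt\eta).
\]
For small $\eta$ this contradicts Lemma~\ref{lem:bochner}, because $\mathcal I_K(\rho)=o(1)$.
\end{proof}

\subsection{Glauber dynamics reaches the threshold}

\begin{corollary}\label{cor:fine}
Fix $0<\beta\le1$. Almost surely, $I_{\pi_\beta}(\nu)=o(1)$ implies that $(|R|,U)\to(r_*,e_*)$ in probability under $\nu$.
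\end{corollary}
\begin{proof}
If $\theta\le1$, the first two cases of Corollary~\ref{cor:classify} coincide. Suppose that $\theta>1$ and the second case occurs. Then Corollary~\ref{cor:local} with $F=|R|$ produces a sequence forbidden by Proposition~\ref{prop:saddle}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\|M\|=O(1)$, the right side of \eqref{eq:budget} is $O(n)$. So from any $x_0$, all but an $o(1)$ fraction of the times $t\in[0,T]$ satisfy $I_{\pi_\beta}(\nu_t)\le\sqrt{n/T}=o(1)$. Corollary~\ref{cor:fine} holds for every sequence of such distributions, and hence uniformly over them. The criterion for $r_*>0$ is Lemma~\ref{lem:scalar}.
\end{proof}

\subsection{Annealing reaches the posterior}

\begin{proof}[Proof of Theorem~\ref{thm:anneal}]
Let $H=\frac1{2n}\ip{x,Mx}=\frac12(U+\lambda R^2)$ and $\mathcal Z_\beta=\sum_xe^{n\beta H(x)}$. Define
\[
\phi(\beta,r)=\min_q\mathrm{RS}(\beta,\theta r,q)-\theta r^2/2 .
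\]
On $\{R=r\}$, the spike contributes $\theta r\ip{\sigma,x}-n\theta r^2/2$ to the exponent. By Fact~\ref{fact:guerra} and Gaussian concentration, almost surely and uniformly in $r$ and $\beta\le\lambda$,
\begin{equation}\label{eq:slice}
\sum_{x:R(x)=r}e^{n\beta H(x)}\le e^{n\phi(\beta,r)+o(n)}.
\end{equation}
We have $\partial_r\phi=\theta(\mathfrak m(\theta r)-r)$. By Lemma~\ref{lem:scalar}, the maximizers of $\phi(\beta,\cdot)$ are exactly $\pm r_*$. In particular, $r_*$ and $e_*$ are continuous in $\beta$. Let $\Phi(\beta)=\phi(\beta,r_*)$. The envelope theorem gives $\Phi'=\frac12(e_*+\lambda r_*^2)$, and $\Phi(0)=\log2$.

\emph{Step 1: The dissipation budget.}
Let $\nu^\beta$ be the law of the chain when the inverse temperature reaches $\beta$. Let $I^\beta=I_{\pi_\beta}(\nu^\beta)$. The entropy produced so far, per spin, is
\[
u(\beta)=\frac T{\lambda n}\int_0^\beta I^s\,ds.
\]
Differentiating $\beta\E H+\mathrm{Ent}/n$ along the chain gives
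\begin{equation}\label{eq:balance}
\frac1n\big(\log\mathcal Z_\beta-\KL{\nu^\beta}{\pi_\beta}\big)=\log2+\int_0^\beta\E_{\nu^s}H\,ds+u(\beta).
\end{equation}
Let $\delta(s)=|\Phi'(s)-\E_{\nu^s}H|$, which is bounded. By \eqref{eq:slice},
\begin{equation}\label{eq:dissip}
u(\beta)+\frac1n\KL{\nu^\beta}{\pi_\beta}\le\int_0^\beta\delta(s)\,ds+o(1).
\end{equation}
Thus $u=O(1)$. Since $T=\omega(n)$, we get $\int_0^\lambda I^s\,ds\to0$.

It suffices to prove the theorem along a further subsequence of any given subsequence. So we may assume $I^\beta\to0$ for almost every $\beta$. By Fubini's theorem, almost surely Corollary~\ref{cor:fine} holds for almost every $\beta\le1$. Hence $(|R|,U)\to(r_*,e_*)$ and $\delta(\beta)\to0$ for almost every $\beta\le1$. Fix one such value $\beta_1\in(1/\lambda,1)$.

\emph{Step 2: An energy barrier.}
By Lemma~\ref{lem:scalar}, there are a smooth function $e_0$ and $\eta>0$ such that $e_*+4\eta\le e_0\le\bar e-4\eta$ on $[\beta_1,\lambda]$. We claim that for all $\beta$ in this interval and all $\nu$,
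\begin{equation}\label{eq:barrier}
\nu\big(|U-e_0(\beta)|\le2\eta\big)\le CI_{\pi_\beta}(\nu)/n+e^{-\eta\sqrt n/2}.
\end{equation}
By Corollary~\ref{cor:classify} and compactness, every $\nu'$ with $\nu'(|U-e_0|\le3\eta)\ge1/2$ has $S_{\pi_\beta}(\nu')\ge cn$. Suppose the left side of \eqref{eq:barrier} exceeds $e^{-\eta\sqrt n/2}$. Then reweighting $\nu$ by $\zeta=\exp(-\sqrt n(|U-e_0|-2\eta)_+)$ gives such a $\nu'$. Lemma~\ref{lem:basic}(c) yields $cn\le2I_{\pi_\beta}(\nu)/\E_\nu\zeta+C$. Since $\E_\nu\zeta$ is at least the left side of \eqref{eq:barrier}, the claim follows.

\emph{Step 3: The barrier is not crossed.}
Let $\chi$ be smooth and nondecreasing, equal to $0$ below $-\eta$ and to $1$ above $\eta$. Put $p(\beta)=\E_{\nu^\beta}\chi(U-e_0(\beta))$, so that $p(\beta_1)=o(1)$. A single flip changes $U$ by $O(n^{-1/2})$, and $\sum_i|D_iU|\le C$. So the time derivative of $p$ is at most $C\nu^\beta(|U-e_0|\le2\eta)$. Since $T$ is polynomial, \eqref{eq:barrier} gives
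\[
p(\beta)\le Cu(\beta)+o(1)\qquad\text{uniformly on }[\beta_1,\lambda].
\]
On the other hand, Corollary~\ref{cor:classify} gives $\delta(\beta)\le Cp(\beta)+o(1)$ for almost every $\beta\ge\beta_1$. By \eqref{eq:dissip} and dominated convergence,
\[
u(\beta)\le o(1)+C\int_{\beta_1}^\beta u(s)\,ds .
\]
Gr\"onwall's inequality gives $u(\lambda)=o(1)$, and therefore $\int_0^\lambda\delta=o(1)$. Now \eqref{eq:dissip} shows that $\KL{\nu_T}{\pi_\lambda}=o(n)$.

Finally, \eqref{eq:balance} gives $\log\mathcal Z_\lambda\ge n\Phi(\lambda)-o(n)$. Together with \eqref{eq:slice}, this shows that $\pi_\lambda(||R|-r_*|>\eps)$ is exponentially small for each $\eps>0$. By \eqref{eq:event}, the same event has probability $o(1)$ under $\nu_T$.
\end{proof}

\end{document}
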